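\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Crossover from quantum diffusion to localization\\ for 1d random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 1d block Anderson model: an infinite Hermitian band matrix with independent $W\times W$ GUE blocks on the diagonal and identity blocks next to it, at any fixed strength of the disorder. We prove that, as $W\to\infty$, the averaged distribution of a quantum particle at time $\tau W^2$, on the scale of $W$ blocks, converges for every $\tau$. The limit is given by a universal family of measures with an explicit Laplace transform in time. This family starts as the heat kernel and ends at Gogolin's localized profile. The proof is based on the supersymmetric transfer operator approach of \cite{SS}.
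\end{abstract}

\section{Introduction}

Random band matrices (RBM) of width $W$ are a standard model of a disordered wire with $W$ channels. In dimension one their localization length is of order $W^2$ matrix indices, or $W$ blocks of size $W$ (see \cite{CMI}, \cite{FM}). This scale has a static and a dynamical meaning. The static one is the transition from Wigner -- Dyson to Poisson statistics when the size of the matrix passes $W^2$. The dynamical one concerns a particle in an infinite wire, which should diffuse up to times of order $W^2$ and then stop.

The physical theory of this slowing down is due to Efetov and Larkin \cite{EL} (see also \cite{Ef}). It predicts that at times $t\asymp W^2$ the shape of the wave packet is universal and is governed by the transfer operator of a supersymmetric (SUSY) sigma-model. The final shape should be the one found by Gogolin \cite{Go} for a single weakly disordered channel. The scaling was studied numerically for RBM in \cite{IKPT}, and some correlation functions of the sigma-model were computed exactly in \cite{SO}, \cite{KO}.

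Rigorous results approach this time scale from both sides. Quantum diffusion was proved for $t\ll W^{1/3}$ in \cite{EK}. The flow methods of \cite{YY}, \cite{ER} give the diffusion profile of the resolvent at distance $\eta\ge W^{-2+c}$ from the spectrum, which corresponds to $t\le W^{2-c}$; for block Anderson models see \cite{TYY}, \cite{Fu}. On the other side, localization on the scale $W^2$ was established in \cite{Dr1} for RBM and in \cite{Dr2}, \cite{Yin} for block Anderson models. The static problem is now well understood: see \cite{SS}, \cite{YY} for Wigner -- Dyson statistics, \cite{FZ} for Poisson statistics, and \cite{GR} for the eigenvalues and the mass profiles of eigenvectors on a ring of critical size. To our knowledge, the dynamics at $t\asymp W^2$, where both diffusion and localization are visible, has remained open.

The aim of this paper is to solve this problem for the block Anderson model (see \cite{We}, \cite{PSSS}). This is the operator in $\ell^2(\mathbb{Z})\otimes\mathbb{C}^W$ given by
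\begin{equation}\label{H}
(H\psi)_x=\psi_{x-1}+\psi_{x+1}+\sigma V_x\psi_x,\qquad x\in\mathbb{Z},
\end{equation}
where $\sigma>0$ is fixed and $V_x$ are independent GUE matrices with entries of variance $1/W$. For $\Im z>0$ let $g=g(z)$ and $h=h(z)$ be the solutions in the upper half-plane of
\begin{equation}\label{gh}
g=\int_0^{2\pi}\frac{dk/2\pi}{2\cos k-z-\sigma^2g},\qquad h=\frac{1}{-z-\sigma^2g-h};\qquad\text{then}\quad g=h+h^2g .
\end{equation}
By \cite{Bi}, $g$ is continuous up to the real axis and $\rho(E)=\pi^{-1}\Im g(E)$ is a probability density. In the bulk $\{E:\rho(E)>0\}$ we have $\Im h(E)>0$, and we set
\begin{equation}\label{ell}
\ell(E)=\frac{4(\Im h(E))^2}{\sigma^2|h(E)|^2},\qquad t_*(E)=2\pi\rho(E)\ell(E).
\end{equation}
Write $|X|^2=X^*X$. For a bounded uniformly continuous $f\ge0$ consider the measure
\begin{equation}\label{nuW}
\nu^{W,f}_\tau=\frac1W\sum_{x\in\mathbb{Z}}\E\,\tr\big|\big(f(H)e^{-i\tau W^2H}\big)_{x0}\big|^2\,\delta_{x/W}.
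\end{equation}
For $f=1$ this is the averaged law of the rescaled position, at time $\tau W^2$, of a particle started from one orbital of the block $0$. A general $f$ selects the energy.

Our main result is the following theorem.

\begin{theorem}\label{t:1}
There is a weakly continuous family $(\nu_\tau)_{\tau\ge0}$ of probability measures on $\mathbb{R}$ such that for all $\sigma>0$, $\tau\ge0$, $f$ as above, and bounded continuous $\varphi$
\begin{equation}\label{main}
\lim_{W\to\infty}\int\varphi\,d\nu_\tau^{W,f}=\int_{\rho>0}dE\,\rho(E)f^2(E)\int\varphi(\ell(E)y)\,\nu_{\tau/t_*(E)}(dy).
\end{equation}
It is determined by $\eps\int_0^\infty e^{-\eps\tau}\nu_\tau\,d\tau=p_\eps(y)dy$, $\eps>0$, with $p_\eps$ of (\ref{p}) below. Moreover,

(i) as $\tau\to0$, the law of $y/\sqrt\tau$ under $\nu_\tau$ tends to the centered Gaussian law of variance $2$;

(ii) as $\tau\to\infty$, $\tau^{-1}\int_0^\tau\nu_{\tau'}d\tau'$ tends weakly to the probability measure with density
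\begin{equation}\label{p0}
p_0(y)=\frac{\pi^2}{16}\int_0^\infty\mu\sinh(\pi\mu)\Big(\frac{1+\mu^2}{1+\cosh\pi\mu}\Big)^2e^{-(1+\mu^2)|y|/4}\,d\mu .
\end{equation}
\end{theorem}

To define $p_\eps$, let $(u,v)\in\Omega=[-1,0]\times[0,\infty)$ and set
\begin{gather}\label{D}
\alpha=-u(1+u),\quad\beta=v(1+v),\quad\zeta=v-u,\quad\kappa=\frac{u+v+2uv}{\zeta},\\
\cD=\alpha\partial_u^2+\beta\partial_v^2-\kappa(\partial_u+\partial_v).\notag
\end{gather}
On pairs of functions introduce the operators
\begin{equation}\label{K}
\cK\begin{pmatrix}A\\B\end{pmatrix}=\begin{pmatrix}\cD A+\alpha'\partial_uA+2\beta\zeta^{-2}(B-A)\\ \cD B+\beta'\partial_vB+2\alpha\zeta^{-2}(A-B)\end{pmatrix},\qquad \cK_\eps=\cK-\eps\zeta,
\end{equation}
and the norm $\|(A,B)\|^2=\int_\Omega(\alpha|A|^2+\beta|B|^2)\zeta^{-2}dudv$. Let $\mathcal{C}$ be the set of pairs which are smooth on $\Omega$, decrease rapidly in $v$ with all derivatives, and satisfy $A(0,0)=B(0,0)$. On $\mathcal{C}$ the operator $\cK_\eps$ is symmetric and negative (see Section \ref{s:Psi}). We keep the same symbol for its Friedrichs extension. Finally, with the modified Bessel functions $I_k,K_k$, put
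\begin{gather}\label{Psi}
\Psi=\theta_1I_1(\theta_1)K_0(\theta_2)+\theta_2I_0(\theta_1)K_1(\theta_2),\quad\theta_1=2\sqrt{\eps(1+u)},\quad\theta_2=2\sqrt{\eps(1+v)},\\
p_\eps(y)=\eps\big(e^{|y|\cK_\eps}\vec\Psi,\vec\Psi\big),\qquad\vec\Psi=(\Psi,\Psi).\label{p}
\end{gather}

The proof follows the SUSY transfer operator approach developed by M. and T. Shcherbina \cite{SS:sigma}, \cite{SS} for the eigenvalue correlations of RBM. Their idea is to write the quantity of interest through ratios of determinants, to add the blocks one at a time, and to show that the massive modes of the resulting transfer operator contract. What remains is a small matrix of operators on the product of a compact and a hyperbolic space. Our $u$ and $v$ are the radial coordinates of these two spaces, and $\cK$ is the small matrix needed for transport.

In \cite{SS} the wire is much shorter than the localization length, so that in the end the diffusion on the two spaces drops out. Here the wire is infinite and the diffusion has to be kept. For this reason we do not write the Berezin integral. We apply the transfer operator directly to the ratios of determinants, where it is a Markov operator, and control all massive modes by one scalar inequality (see (\ref{gap})).

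Several other ingredients are borrowed. The relation between ratios of determinants of scattering matrices and the sigma-model goes back to \cite{Re}, \cite{BF}. The function (\ref{Psi}) is the zero mode found in \cite{SO}. Formula (\ref{p}) is a unitary class version of the prediction of \cite{EL}, and (\ref{p0}) is the profile of \cite{Go}. Switching on a Gaussian block by a Brownian motion with a moving self-energy is the method of characteristics (see \cite{SW}, \cite{YY}). We use that the hopping in (\ref{H}) is deterministic, and we do not treat the Gaussian hopping of \cite{SS}.

Let $\cG=(H-E-i\eta)^{-1}$. By the Plancherel theorem,
\begin{equation}\label{Pl}
2\eta\int_0^\infty e^{-2\eta t}\,\tr\big|(f(H)e^{-itH})_{x0}\big|^2dt=\frac\eta\pi\int\tr\big|(\cG f(H))_{x0}\big|^2dE .
\end{equation}
This reduces Theorem \ref{t:1} to the next two theorems (see Section \ref{s:t1}).

\begin{theorem}\label{t:2}
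Let $E_W\to E$ with $\rho(E)>0$, and let $\eta=\eta_W$ satisfy $2t_*(E)W^2\eta\to\eps\in(0,\infty)$. Then for $\cG=(H-E_W-i\eta)^{-1}$ the measures
\begin{equation}\label{piW}
\pi_W=\frac{\eta}{\pi\rho(E)W}\sum_{x\in\mathbb{Z}}\E\,\tr|\cG_{x0}|^2\,\delta_{x/(\ell(E)W)}
\end{equation}
converge to $p_\eps(y)dy$ weakly and with all moments.
\end{theorem}

\begin{theorem}\label{t:3}
The function $p_\eps$ is a probability density. As $\eps\to\infty$, $\eps^{-1/2}p_\eps(y/\sqrt\eps)$ tends weakly to $\frac12e^{-|y|}$. As $\eps\to0$, $p_\eps\to p_0$ in $L^1(\mathbb{R})$.
\end{theorem}

In particular, the mean square displacement $\int y^2d\pi_W$ tends to $4\eps((-\cK_\eps)^{-3}\vec\Psi,\vec\Psi)$.

Below $\langle X\rangle=W^{-1}\tr X$ for $W\times W$ matrices, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. Positive constants $C,c$ may depend on $\sigma,E,\eps$, but not on $W$ or on the site $x$.

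\section{Representation of the resolvent in the operator form}

\subsection{A wire with a lead}

We work under the assumptions of Theorem \ref{t:2}, so $\eta\asymp W^{-2}$. Put $z=E_W+i\eta$, $g=g(z)$, $h=h(z)$. Write $V_x=V_x(1)$, where $V_x(t)$ are independent Hermitian Brownian motions with $dV\,X\,dV=\langle X\rangle dt$.

For $x\in\mathbb{Z}$, $t\in[0,1]$ let $H_{x,t}$ be the restriction of $H$ to the sites $\le x$, in which $\sigma V_x$ is replaced by
\[
\sigma V_x(t)-b(t),\qquad b(t)=h+(1-t)\sigma^2g .
\]
The term $b(t)$ represents the part of the wire whose disorder is not yet switched on. Set $a=a(t)=\Im b(t)\in[c,C]$ and $G=(H_{x,t}-z)^{-1}$. Up to a shift, the law of $G$ does not depend on $x$; we call this stationarity.

Conjugation by $e^{\pm c\eta x}$ changes the hopping by at most $\eta/2$ in norm. Hence $\cG$, $G$, and any such resolvent with a dissipative block diagonal potential obey the Combes--Thomas bound
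\begin{equation}\label{CT}
\|G_{yy'}\|\le2\eta^{-1}e^{-c\eta|y-y'|}.
\end{equation}

Let $\iota$ be the embedding of $\mathbb{C}^W$ as the block $x$, and define
\begin{gather*}
R=\iota^*G\iota,\qquad\delta=\langle R\rangle-g,\qquad S=1+2i\eta G,\qquad r=1+2iaR,\\
\Gamma=2\sqrt{\eta a}\,G\iota,\qquad\tilde\Gamma=2\sqrt{\eta a}\,G^*\iota,\qquad N=\Gamma\tilde\Gamma^*.
\end{gather*}
The Ward identity $\Im G=G(\eta+a\iota\iota^*)G^*=G^*(\eta+a\iota\iota^*)G$ means that the scattering matrix
$\begin{pmatrix}S&i\Gamma\\ i\tilde\Gamma^*&r\end{pmatrix}$ is unitary. Therefore
\begin{gather}\label{unit}
Q:=\Gamma\Gamma^*=1-SS^*,\qquad\tilde Q:=\tilde\Gamma\tilde\Gamma^*=1-S^*S,\qquad S^*\Gamma=\tilde\Gamma r,\qquad S\tilde\Gamma=\Gamma r^*,\\
T:=\Gamma^*\Gamma=1-r^*r,\qquad\tilde T:=\tilde\Gamma^*\tilde\Gamma=1-rr^*,\qquad\Im R=aR^*R+T/4a .\label{Ward}
\end{gather}
The operators $Q,\tilde Q,T,\tilde T$ have the same non-zero eigenvalues, and these lie in $(0,1]$. We denote their common trace by $q$. Then $q\le W$, $\|N\|_1\le q$, and $\|R\|\le1/a$.

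One step of the transfer operator has two parts. First $t$ runs from $0$ to $1$. It\^o's formula gives
\begin{equation}\label{dG}
dG=-\sigma G\iota\,dV\iota^*G+\sigma^2\delta\,G\iota\iota^*G\,dt,\qquad dS=\frac{i}{2a}\big(-\sigma\Gamma\,dV\,\tilde\Gamma^*+\sigma^2\delta N\,dt\big).
\end{equation}
Put $\gamma=\sigma^2/4a^2$. For bounded $X,X'$ we obtain, in units of $\gamma\,dt/W$,
\begin{gather}\label{rule1}
dS\,X\,dS^*=Q\,\tr X\tilde Q,\quad dS^*X\,dS=\tilde Q\,\tr XQ,\quad\tr(XdS)\,\tr(X'dS^*)=\tr XQX'\tilde Q,\\
dS\,X\,dS=-N\,\tr XN,\qquad\tr(XdS)\,\tr(X'dS)=-\tr XNX'N .\label{rule2}
\end{gather}

In the second part we pass from $(x,1)$ to $(x+1,0)$, and we mark the new values by the superscript $+$. By (\ref{gh}), $(-z-b(0))^{-1}=h$. The Schur complement formula then shows that $G^+$ coincides with $G$ on the old sites, and
\[
G^+_{y,x+1}=-hG_{yx},\qquad G^+_{x+1,y}=-hG_{xy}\quad(y\le x),\qquad R^+=h+h^2R.
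\]
Let $\vartheta=-h\sqrt{a(0)/a(1)}$. Since $a(1)=\Im h=|h|^2(\eta+a(0))$, we have $1-C\eta\le|\vartheta|\le1$, and
\begin{gather}\label{jump}
\Gamma^+=\vartheta\Gamma\oplus2\sqrt{\eta a(0)}\,R^+,\qquad\tilde\Gamma^+=\bar\vartheta\tilde\Gamma\oplus2\sqrt{\eta a(0)}\,(R^+)^*,\\
a(0)\delta^+=\vartheta^2a(1)\delta,\qquad r^+=\vartheta^2r+O(\eta).\notag
\end{gather}
The constants (\ref{ell}) come from the relations
\begin{gather}\label{clock}
\bar\gamma:=\int_0^1\gamma\,dt=\frac{\sigma^2}{4a(0)a(1)}\to\frac1{\ell(E)},\\
m:=4\eta a(0)\tr|R^+|^2=\frac{\eps+o(1)}{\ell(E)W}+O\big(\eta(W|\delta^+|+q^+)\big).\label{m}
\end{gather}
Here (\ref{m}) follows from (\ref{Ward}), and its $o(1)$ is non-random.

\subsection{Generating functions}

Let $\varphi,\chi:\mathbb{Z}\to[0,1]$ act by multiplication, and let $T_\varphi=\Gamma^*\varphi\Gamma$, $\tilde T_\chi=\tilde\Gamma^*\chi\tilde\Gamma$. For $w>-1$ set
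\begin{gather*}
L_w=(1+wQ)^{-1},\qquad Y_w=QL_w,\qquad M_w=L_wS,\qquad Z=M_u-M_v=\zeta QL_uL_vS,\\
q_w=\tr Y_w,\qquad j_w=\tr\varphi Y_w,\qquad\tilde j_w=\tr\chi\tilde Y_w,\qquad j=j_0,\qquad\tilde j=\tilde j_0 ,
\end{gather*}
where $\tilde L_w,\tilde Y_w$ are built from $\tilde Q$. The generating functions are
\begin{gather}\label{F}
F=\frac{\det(1+uQ)}{\det(1+vQ)},\qquad(A,B)=F\cdot(j_u,j_v),\qquad(\tilde A,\tilde B)=F\cdot(\tilde j_u,\tilde j_v),\\
\Phi=F\cdot\big(\alpha j_u\tilde j_u+\beta j_v\tilde j_v+\tr\varphi Z\chi Z^*\big).\notag
\end{gather}
Thus $F$ is the ratio of a fermionic and a bosonic determinant, $A,B,\tilde A,\tilde B$ carry one source, and $\Phi$ carries two. For finitely supported $\varphi$, the quantity we want to find is
\begin{equation}\label{P}
P=4\eta^2\,\tr\varphi G\chi G^*=\tr\varphi(S-1)\chi(S-1)^*.
\end{equation}

Let $\cL$ be the second order operator on functions of $S$ given by It\^o's formula with the rules (\ref{rule1}), with no drift, and with all products (\ref{rule2}) set to zero. It is the main part of the transfer operator. The next proposition says that on (\ref{F}) it acts only through $u$ and $v$.

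\begin{proposition}\label{p:main}
For $(u,v)\in\Omega$ with $u>-1$ and $\zeta>0$,
\[
\cL F=\cD F,\quad\cL(A,B)=\cK(A,B),\quad\cL(\tilde A,\tilde B)=\cK(\tilde A,\tilde B),\quad\cL\Phi=\cD\Phi,\quad\cL P=j\tilde j .
\]
\end{proposition}

\begin{lemma}\label{l:reg}
The functions (\ref{F}) extend smoothly to $\Omega$, and $0\le F\le1$. Their derivatives of order $k\ge0$ in $(u,v)$ are bounded by $C_k(1+v)^2(1+q)^{k+2}F(0,v)$. Moreover,
\begin{equation}\label{Phi0}
\partial_v\Phi(0,0)=-\partial_u\Phi(0,0)=j\tilde j,\qquad0\le\Phi\le C\zeta(1+v)(1+q)j .
\end{equation}
\end{lemma}

Both statements are algebraic. They are proved in Section \ref{s:aux}.

\section{Proof of Theorem \ref{t:2}}

We write $X\prec X'$ if for every $k>0$ and all large $W$, uniformly in $x$,
\[
\mathbf{P}\{|X|>W^{1/k}X'+W^{-k}\}\le W^{-k}.
\]
All quantities to which this is applied are bounded by a power of $W$, so exceptional events do not matter in expectations. We need two lemmas, whose proofs are given in Section \ref{s:mass}. The first shows that the massive modes $\delta$ and $N$ are small.

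\begin{lemma}\label{l:mass}
For every $k$ we have $\E\sup_t(W|\delta|+q)^k\le C_k$. Moreover, $\sup_t\|N\|_2\prec W^{-1/2}$, and for any $\varphi:\mathbb{Z}\to[0,1]$
\begin{equation}\label{X}
\sup_t|\tr S^*\varphi N|\prec W^{-1/2}j(x,0)+W^{-1}\max_{x-\log^2W\le y\le x}\varphi_y .
\end{equation}
In particular, $\tr S^*N$, $\tr S^*\varphi N$ and $\tr\chi S^*N$ are all $\prec W^{-1/2}$.
\end{lemma}

\begin{lemma}\label{l:dec}
If $\varphi_y=0$ for $y>x_0$, then for $x\ge x_0$ and every $k$
\[
\E\sup_tj(x,t)\le Ce^{-c(x-x_0)/W}+C_kW^{-k}.
\]
\end{lemma}

Until Section \ref{s:remove} we take $\varphi_x=\varphi(x/\ell W)$, $\chi_x=\chi(x/\ell W)$, where $\ell=\ell(E)$ and $\varphi,\chi:\mathbb{R}\to[0,1]$ are continuous with compact support.

\subsection{Reduction to the main part}

Fix $(u,v)$ as in Proposition \ref{p:main}, and let $f$ be one of the functions (\ref{F}). We claim that
\begin{equation}\label{red}
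\frac{d}{dt}\E f=\frac\gamma W\,\E\,\cL f+O(W^{-4/3}).
\end{equation}
Indeed, by (\ref{dG}) and (\ref{rule2}), the drift of $f$ differs from $\gamma W^{-1}\cL f$ by a combination of the terms
\begin{equation}\label{err}
\delta\,\tr XN,\qquad W^{-1}\tr XNX'N,\qquad W^{-1}\tr XN\cdot\tr X'N
\end{equation}
and their conjugates, with coefficients polynomially bounded in $q$. The bounded operators $X,X'$ come from the first differentials $\tr(XdS)$ and the second differentials $\tr(XdS\,X'dS)$ of the four blocks $\log F$, $j_w$, $\tilde j_w$, $\tr\varphi Z\chi Z^*$.

Call $X$ admissible if it is a bounded linear combination of $S^*$, $S^*\varphi$, $\chi S^*$ and of an operator of Hilbert--Schmidt norm at most $C\sqrt q$. By Lemma \ref{l:mass}, $\tr XN\prec W^{-1/2}$ for such $X$. We have $\|L_w-1\|_2+\|Z\|_2\le C\sqrt q$, and
\begin{gather}\label{diff}
dQ=-dS\,S^*-S\,dS^*,\qquad dY_w=L_w\,dQ\,L_w,\\ dM_w=(1+w)L_w\,dS\,\tilde L_w+wM_w\,dS^*M_w\notag
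\end{gather}
to the first order. So in both differentials of the first three blocks we may take $X$ to be a multiple of $S^*L_w$, $S^*L_w\varphi L_w$ and $\tilde L_w\chi\tilde L_wS^*$ respectively. For the last block, $X$ contains $Z$ or $Z^*$ unless both of these factors are differentiated. In that case $X$ is a multiple of $M_{w'}^*\varphi L_w$. Thus $X$ in (\ref{err}) is always admissible. Since $|\tr X'N|\le Cq$, all terms (\ref{err}) are $\prec W^{-3/2}$, and (\ref{red}) follows.

Now consider the passage to the next site. By (\ref{jump}),
\[
T_\varphi^+=|\vartheta|^2T_\varphi+4\eta a(0)\varphi_{x+1}|R^+|^2 .
\]
The last term has norm $O(\eta)$ and trace $\varphi_{x+1}m$. The same holds for $T$ and $\tilde T_\chi$. Hence, up to errors $O(\eta(1+q))$,
\[
\log F^+=\log F-\zeta m,\qquad j_w^+=j_w+\varphi_{x+1}m,\qquad\tilde j_w^+=\tilde j_w+\chi_{x+1}m .
\]
By (\ref{unit}), $\tr\varphi Z\chi Z^*=\zeta^2\,\tr T_\varphi\,\mathcal{N}r^*\tilde T_\chi r\,\mathcal{N}$ with $\mathcal{N}=(1+uT)^{-1}(1+vT)^{-1}$. Each factor here changes by $O(\eta)$ in norm, $r$ up to a phase. So this trace changes by $O(\eta(1+q))$. Consequently, up to errors $\prec W^{-2}$,
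\begin{align}
F^+-F&=-m\zeta F,\qquad(A,B)^+-(A,B)=m\big(-\zeta(A,B)+\varphi_{x+1}(F,F)\big),\notag\\
\Phi^+-\Phi&=m\big(-\zeta\Phi+\varphi_{x+1}(\alpha\tilde A+\beta\tilde B)+\chi_{x+1}(\alpha A+\beta B)\big),\label{jumpF}
\end{align}
and similarly for $(\tilde A,\tilde B)$.

For $P$ the terms (\ref{rule2}) do not appear, and we have
\begin{gather}\label{dP}
\frac d{dt}\E P=\frac\gamma W\E j\tilde j+O\big(\E|\delta|\,|\tr\varphi N\chi(S-1)^*|\big),\\ 0\le P^+-P\le C\eta(\varphi_{x+1}\tilde j^++\chi_{x+1}j^+).\notag
\end{gather}
The trace in (\ref{dP}) is bounded both by $2\sqrt{jq}$ and by $\|N\|_2\sqrt P$. Since $P=0$ to the left of the supports, the first bound gives $\E P\le C$ for $x\le CW$. The second one then shows that the error in (\ref{dP}) is $O(W^{-4/3})$ in this range.

\subsection{Analysis of the limiting equations}

We regard all averages as functions of
\[
s=\frac1{\ell W}\Big(x+\bar\gamma^{-1}\int_0^t\gamma\,dt'\Big).
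\]
By (\ref{clock}), $ds=(1+o(1))\gamma\,dt/W$. By Lemmas \ref{l:reg} and \ref{l:mass}, all $(u,v)$-derivatives of the averages of (\ref{F}) are locally bounded on $\Omega$, uniformly in $s$ and $W$. By (\ref{red}) and (\ref{jumpF}), these averages are asymptotically equicontinuous in $s$ on a dense set of $(u,v)$. Thus along a subsequence they converge, with all $(u,v)$-derivatives, locally uniformly on $\mathbb{R}\times\Omega$. By (\ref{dP}) we may assume that $\E P$ converges too.

Denote the limits of the averages of $F$, $(A,B)$, $(\tilde A,\tilde B)$, $\Phi$, $P$ by $\mathsf{F}$, $\mathsf{U}=(\mathsf{A},\mathsf{B})$, $\tilde{\mathsf{U}}=(\tilde{\mathsf{A}},\tilde{\mathsf{B}})$, $\mathsf{\Phi}$, $\mathsf{P}$. Sum (\ref{red}), (\ref{jumpF}) and (\ref{dP}) over $O(W)$ sites, and use (\ref{m}), (\ref{Phi0}) and Proposition \ref{p:main}. For $\zeta>0$ we get
\begin{align}
\partial_s\mathsf{F}&=(\cD-\eps\zeta)\mathsf{F},\label{eF}\\
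\partial_s\mathsf{U}&=\cK_\eps\mathsf{U}+\eps\varphi(s)(\mathsf{F},\mathsf{F}),\qquad\partial_s\tilde{\mathsf{U}}=\cK_\eps\tilde{\mathsf{U}}+\eps\chi(s)(\mathsf{F},\mathsf{F}),\label{eU}\\
\partial_s\mathsf{\Phi}&=(\cD-\eps\zeta)\mathsf{\Phi}+\eps\varphi(s)(\alpha\tilde{\mathsf{A}}+\beta\tilde{\mathsf{B}})+\eps\chi(s)(\alpha\mathsf{A}+\beta\mathsf{B}),\label{ePhi}\\
\partial_s\mathsf{P}&=\partial_v\mathsf{\Phi}(s;0,0).\label{eP}
\end{align}
All these functions except $\mathsf{F}$ vanish for large negative $s$.

By stationarity $\mathsf{F}$ does not depend on $s$. So it is a bounded smooth solution of $\cD\mathsf{F}=\eps\zeta\mathsf{F}$ with $\mathsf{F}(0,0)=1$, and Lemma \ref{l:Psi} below gives $\mathsf{F}=\Psi$. Lemma \ref{l:reg}, the Schwarz inequality and $F^2\le F$ now show that $\mathsf{U},\tilde{\mathsf{U}},\mathsf{\Phi}$ and their derivatives are bounded by $C_k(1+v)^2\Psi(0,v)^{1/2}$. This bound decreases rapidly. Also $A(0,0)=B(0,0)=j$. Hence $\mathsf{U}(s)\in\mathcal{C}$, and (\ref{eU}) holds in the Hilbert space of $\cK_\eps$. By Duhamel's formula,
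\begin{equation}\label{Duh}
\mathsf{U}(s)=\eps\int_{-\infty}^s\varphi(s')e^{(s-s')\cK_\eps}\vec\Psi\,ds',\qquad\tilde{\mathsf{U}}(s)=\eps\int_{-\infty}^s\chi(s')e^{(s-s')\cK_\eps}\vec\Psi\,ds'.
\end{equation}

To find $\mathsf{P}$ we use the divergence form
\begin{equation}\label{div}
\zeta^{-2}\cD=\partial_u\,\alpha\zeta^{-2}\partial_u+\partial_v\,\beta\zeta^{-2}\partial_v .
\end{equation}
Apply Green's formula in $\Omega\cap\{\zeta>\zeta_0\}$. The sides of $\Omega$ give nothing, since $\alpha$ or $\beta$ vanishes there. On the segment $\zeta=\zeta_0$ we use $\alpha+\beta=\zeta(1+u+v)$ and (\ref{Phi0}). We obtain
\begin{multline*}
\int_{\zeta>\zeta_0}\Psi\,(\cD-\eps\zeta)\mathsf{\Phi}\,\frac{dudv}{\zeta^2}=\frac1{\zeta_0^2}\int_{-\zeta_0}^0\big[\alpha(\Psi\mathsf{\Phi}_u-\mathsf{\Phi}\Psi_u)-\beta(\Psi\mathsf{\Phi}_v-\mathsf{\Phi}\Psi_v)\big]du\\
=-\partial_v\mathsf{\Phi}(s;0,0)+O(\zeta_0).
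\end{multline*}
Integrate (\ref{ePhi}) against $\Psi\zeta^{-2}$ and over $s$, let $\zeta_0\to0$, and add (\ref{eP}). This gives
\[
\mathsf{P}(s)+\int_\Omega\Psi\,\mathsf{\Phi}(s)\frac{dudv}{\zeta^2}=\eps\int_{-\infty}^s\big[\varphi(s')(\tilde{\mathsf{U}}(s'),\vec\Psi)+\chi(s')(\mathsf{U}(s'),\vec\Psi)\big]ds'.
\]
By (\ref{Phi0}) and Lemmas \ref{l:mass}, \ref{l:dec}, the integral on the left tends to zero as $s\to\infty$. Substituting (\ref{Duh}), we arrive at
\begin{equation}\label{Pinf}
\lim_{s\to\infty}\mathsf{P}(s)=\eps\iint\varphi(s)\chi(s')\,p_\eps(s-s')\,ds\,ds'.
\end{equation}

\subsection{Removing the lead}\label{s:remove}

Let $\varphi$ be as above, vanishing to the right of $x_0=O(W)$, and let $\chi:\mathbb{Z}\to[0,1]$ be arbitrary. Put $\mathcal{P}_W=4\eta^2\E\,\tr\varphi\cG\chi\cG^*$. For $x>x_0$, (\ref{dP}), the bound $2\sqrt{jq}$ for the trace in it, and Lemma \ref{l:mass} give
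\[
|\E P(x+1,0)-\E P(x,0)|\le CW^{-1}\big(\E\sup_tj(x,t)\big)^{1/2}.
\]
Sum this up to $x=W^3$ with the help of Lemma \ref{l:dec}. At $x=W^3$, the resolvent identity and (\ref{CT}) give $|\E P-\mathcal{P}_W|\le Ce^{-cW}$. Therefore
\begin{equation}\label{tail}
|\mathcal{P}_W-\E P(x,0)|\le Ce^{-c(x-x_0)/W}+C_kW^{-k},\qquad x_0<x\le W^3 .
\end{equation}

For continuous compactly supported $\chi$, (\ref{Pinf}) and (\ref{tail}) show that $\mathcal{P}_W$ tends to the right-hand side of (\ref{Pinf}). This limit does not depend on the subsequence. On the other hand, by translation invariance,
\begin{equation}\label{conv}
\mathcal{P}_W=(\eps+o(1))\int\pi_W(dy)\,\frac1{\ell W}\sum_{x}\varphi\Big(\frac x{\ell W}+y\Big)\chi_x .
\end{equation}
Hence the measures $\pi_W$ are locally bounded. Any vague limit of them agrees with $p_\eps$ on all convolutions $\int\varphi(s+y)\chi(s)ds$, and so it equals $p_\eps(y)dy$.

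Finally, take for $\chi$ the indicator of $(x,\infty)$. Then $P(x,0)=0$, and (\ref{tail}), (\ref{conv}) and the reflection symmetry give
\[
\pi_W\{|y|>s\}\le Ce^{-cs}+C_kW^{-k},\qquad1\le s\le cW^2 .
\]
For larger $s$ we use (\ref{CT}). This yields tightness and the convergence of moments. $\square$

\section{Proof of Lemmas \ref{l:mass} and \ref{l:dec}}\label{s:mass}

\textit{Proof of Lemma \ref{l:mass}.} All the massive modes satisfy linear equations with the same coefficient
\[
\lambda=\sigma^2\langle R^2\rangle+a'/a=\sigma^2\big(\langle R^2\rangle-\Im g/a\big),\qquad|\lambda|\le C .
\]
We have $\Re\langle R^2\rangle=\langle R^*R\rangle-2\langle(\Im R)^2\rangle$, and $\langle R^*R\rangle\le\Im\langle R\rangle/a$ by (\ref{Ward}). Hence there are $\delta_0,\lambda_0>0$ such that
\begin{equation}\label{gap}
\Re\lambda\le\sigma^2\big(\Im\delta/a-2(\Im g+\Im\delta)^2\big)\le-\lambda_0,\qquad\text{if }|\delta|\le\delta_0 .
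\end{equation}

\textit{The bound on $\delta$.} By (\ref{dG}),
\[
d(a\delta)=\lambda\,a\delta\,dt-\sigma a\langle R^2dV\rangle ,
\]
and by (\ref{jump}) $|a\delta|$ does not increase in the passage to the next site. Thus
\begin{equation}\label{vc}
a\delta(t)=e^{\int_0^t\lambda}\big(a\delta(0)+\mathcal{M}(t)\big),
\end{equation}
where $\mathcal{M}$ is a martingale with quadratic variation at most $CW^{-2}$.

Consider first the modified wire in which $\sigma V_y$ is replaced by $-\sigma^2g$ for all $y<x-W^3$. Then $R=g$ and $\delta=0$ at $(x-W^3,0)$, while (\ref{gap}) and (\ref{vc}) remain valid. With probability at least $1-Ce^{-cW}$ we have $\sup|\mathcal{M}|\le W^{-1/2}$ on each of the following $W^3+1$ steps. On this event, (\ref{gap}), (\ref{vc}) and induction over the steps give $|\delta|\le CW^{-1/2}$ throughout. At the site $x$, the matrices $R$ of the true and of the modified wire differ by $O(e^{-cW})$. This follows from (\ref{CT}), since the two self-energies of the far part have norm at most $1/\eta$. So for the true wire
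\begin{equation}\label{apr}
\mathbf{P}\{\sup_t|\delta(x,t)|>\delta_0\}\le Ce^{-cW}.
\end{equation}
Now (\ref{vc}) gives, in $L^k(\mathbf{P})$,
\[
\|a\delta(x+1,0)\|_{L^k}\le e^{-\lambda_0}\|a\delta(x,0)\|_{L^k}+C_k/W.
\]
By stationarity $\|\delta(x,0)\|_{L^k}\le C_k/W$. The bound for the supremum over $t$ follows from (\ref{vc}) and Doob's inequality.

\textit{The bound on $q$.} With $\Delta=\sigma V_x(t)+t\sigma^2g$, the resolvent identity reads
\[
G(t)\iota=G(0)\iota\,(1-\Delta R(t)),\qquad G(0)\iota=G(t)\iota\,(1+\Delta R(0)).
\]
Hence for every $\varphi$, including $\varphi=1$,
\begin{equation}\label{comp}
\Theta^{-1}j(x,0)\le j(x,t)\le\Theta\,j(x,0),\qquad\Theta=C\big(1+\sup_t\|V_x(t)\|\big)^2 .
\end{equation}
The factor $\Theta$ is independent of the state at $(x,0)$ and has bounded moments. Also $\Theta\le C'$ outside an event of probability $Ce^{-cW}$.

By (\ref{unit}), $X:=\tr S^*\varphi N=\tr rT_\varphi$, so $|X|\le j$. From (\ref{dG}) and (\ref{rule1}),
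\begin{equation}\label{dj}
dj=-\frac\gamma Wjq\,dt+O(|\delta||X|)\,dt-\frac\sigma a\,\Im\tr(rT_\varphi\,dV).
\end{equation}
The last term has quadratic variation at most $Cj^2dt/W$. Take $\varphi=1$ and apply It\^o's formula to $(1+q)^k$. Since $q^+\le q+C/W$, stationarity gives
\[
\int_0^1\E(1+q)^{k-1}q^2\,dt\le C_k\sup_t\E(1+W|\delta|)(1+q)^k .
\]
By (\ref{comp}), the moments of $1+q(t)$ are comparable for different $t$. Young's inequality and the bound on $\delta$ now yield $\E(1+q(0))^{k+1}\le C_k$. Using (\ref{comp}) again, we get the bound for $\sup_tq$.

\textit{The bound on $N$.} Since $N=4\eta aG\iota\iota^*G$, (\ref{dG}) gives
\begin{equation}\label{dN}
dN=\lambda N\,dt+2\sigma^2\delta\,\Gamma R\tilde\Gamma^*dt-\sigma\Gamma(dV\,R+R\,dV)\tilde\Gamma^* .
\end{equation}
In the norm $\|\cdot\|_2$, the second term is at most $C|\delta|q\,dt$, and the third has quadratic variation at most $Cq^2dt/W$. By (\ref{jump}), $\|N^+-\vartheta^2N\|_2\le C(1+q)/W$. Solve (\ref{dN}) as in (\ref{vc}), and use (\ref{apr}) and the Burkholder inequality in Hilbert space. We get
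\[
\|N(x+1,0)\|_2\le e^{-\lambda_0}\|N(x,0)\|_2+O_\prec(W^{-1/2}).
\]
Since $\|N\|_2\le W$, iterating this over $\log^2W$ sites gives the claim at $t=0$. One more application of (\ref{dN}) gives it for all $t$.

\textit{The bound on $X$.} By (\ref{dG}), (\ref{dN}) and (\ref{unit}), the martingale part of $dX$ is a bounded combination of $\tr rT_\varphi(dV\,R+R\,dV)$ and $\tr T_\varphi\tilde T\,dV$. Its quadratic variation is at most $Cj^2dt/W$. The drift of $X$ is $\lambda X$ plus bounded multiples of
\[
\delta\,\tr rT_\varphi R,\qquad\bar\delta\,\tr N^*\varphi N,\qquad W^{-1}\big(j\,\tr R\tilde T+q\,\tr T_\varphi R\big),
\]
and these are $\prec j/W$. By (\ref{jump}), $X^+=\vartheta^2|\vartheta|^2X+O(\eta j+\varphi_{x+1}/W)$. As before, using (\ref{comp}), we obtain
\[
|X(x+1,0)|\le e^{-\lambda_0}|X(x,0)|+O_\prec\big(W^{-1/2}j(x,0)\big)+C\varphi_{x+1}/W .
\]
By (\ref{dj}) and (\ref{jump}), $j(x+1,0)\ge j(x,0)-O_\prec(W^{-1/2}j(x,0))$. So $j(y,0)\prec j(x,0)$ for $x-\log^2W\le y\le x$, and iteration gives (\ref{X}).

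The bound for $\tr\chi S^*N$ follows from (\ref{X}) applied to the transposed operator $H^T$, which has the same law. $\square$

\medskip
\textit{Proof of Lemma \ref{l:dec}.} By Lemma \ref{l:mass} it suffices to consider $x>x_0+\log^2W$. Then the last term of (\ref{X}) is absent. Put $f=j(1+c_1e^{-q})$ with a small $c_1>0$. By (\ref{dj}), used for $\varphi$ and for $1$, the drift of $f$ is at most
\[
-\frac\gamma Wjq+\frac{Cc_1}Wj\,e^{-q}(q+q^2)+C|\delta|\big(|\tr S^*\varphi N|+j|\tr S^*N|\big).
\]
For small $c_1$ this is at most $-\gamma jq/2W+O_\prec(W^{-3/2}j(x,0))$.

In the passage to the next site $j^+\le j$ and $q^+=|\vartheta|^2q+m$. By (\ref{m}), $q^+\ge q+c/W$ outside an event of probability $C_kW^{-k}$. So outside this event $f^+-f\le-cW^{-1}je^{-q}$.

Combine the two bounds, using (\ref{comp}) on the event $\Theta\le C'$ and $\inf_{q\ge0}(q+e^{-C'q})>0$. We get
\[
\E f(x+1,0)\le(1-c/W)\,\E f(x,0)+C_kW^{-k}.
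\]
It remains to iterate and to apply (\ref{comp}). $\square$

\section{Proof of Theorems \ref{t:3} and \ref{t:1}}

\subsection{Proof of Theorem \ref{t:3}}

Let $\nabla\Psi=(\Psi_u,-\Psi_v)$. By Lemma \ref{l:Psi}, $-\cK_\eps\nabla\Psi=\eps\vec\Psi$. Denote by $\mathfrak{n}_\eps(d\lambda)$ the spectral measure of $-\cK_\eps$ at $\vec\Psi$, multiplied by $2\eps/\lambda$. Then
\[
p_\eps(y)=\int\frac\lambda2e^{-\lambda|y|}\,\mathfrak{n}_\eps(d\lambda),\qquad\int d\mathfrak{n}_\eps=2(\nabla\Psi,\vec\Psi)=\int_\Omega(\alpha\partial_u-\beta\partial_v)\Psi^2\,\frac{dudv}{\zeta^2}.
\]
The vector field $\zeta^{-2}(\alpha,-\beta)$ has zero divergence. So the last integral is the limit of the flux through $\zeta=\zeta_0$, which is $\Psi^2(0,0)=1$. Thus $\mathfrak{n}_\eps$ and $p_\eps$ have mass $1$.

\textit{Large $\eps$.} From (\ref{Psi}),
\[
\Psi_u=2\eps\Big(I_0K_0+\frac{\theta_2}{\theta_1}I_1K_1\Big),\qquad\Psi_v=-2\eps\Big(I_0K_0+\frac{\theta_1}{\theta_2}I_1K_1\Big),
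\]
where $I_k=I_k(\theta_1)$, $K_k=K_k(\theta_2)$. Put $(u,v)=(u',v')/\sqrt\eps$ and $\zeta'=v'-u'$. By the standard asymptotics of the Bessel functions, each of $\Psi$, $\eps^{-1/2}\Psi_u$, $-\eps^{-1/2}\Psi_v$ tends to $e^{-\zeta'}$. For $\eps\ge1$ each is bounded by $Ce^{-(\theta_2-\theta_1)/2}$, and $\theta_2-\theta_1\ge\zeta'/\sqrt{1+\zeta'}$. Since $\iint e^{-2\zeta'}du'dv'/\zeta'=1/2$, dominated convergence gives
\[
\int\frac{\lambda}{\sqrt\eps}\,d\mathfrak{n}_\eps=2\sqrt\eps\,\|\vec\Psi\|^2\to1,\qquad\int\frac{\sqrt\eps}{\lambda}\,d\mathfrak{n}_\eps=\frac2{\sqrt\eps}\|\nabla\Psi\|^2\to1 .
\]
Therefore $\lambda/\sqrt\eps\to1$ in $\mathfrak{n}_\eps$-probability, which is the claim.

\textit{Small $\eps$.} Consider $\mathcal{B}=\partial_ww^2\partial_w-w$ in $L^2(0,\infty)$. It is essentially self-adjoint on $C_c^\infty(0,\infty)$, being unitarily equivalent to $\partial_s^2-\frac14-e^s$ on the line. For $f\in C_c^\infty(0,\infty)$ set $\mathcal{I}_\eps f=\sqrt\eps\,(f(\eps v),f(\eps v))\in\mathcal{C}$.

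For $v\asymp1/\eps$ we have $\beta\zeta^{-2}=1+O(\eps)$, $\alpha\zeta^{-2}=O(\eps^2)$ and $|\kappa|\le1$. Hence (\ref{K}) gives
\[
\|\mathcal{I}_\eps f\|\to\|f\|,\qquad\|\cK_\eps\mathcal{I}_\eps f-\mathcal{I}_\eps\mathcal{B}f\|\to0 .
\]
Next, $\Psi(u,w/\eps)$ tends to $\psi(w)=2\sqrt w\,K_1(2\sqrt w)$ and is bounded by $Ce^{-\sqrt w}$. Since $(\alpha+\beta)\zeta^{-2}=1+(1+2u)/\zeta$, it follows that $\|\sqrt\eps\,\vec\Psi-\mathcal{I}_\eps f\|\to\|\psi-f\|$.

For $k>0$, approximate $\psi$ by elements of the dense set $(k-\mathcal{B})C_c^\infty$. The above relations then give
\[
\eps\|\vec\Psi\|^2\to\|\psi\|^2,\qquad\eps\big((k-\cK_\eps)^{-1}\vec\Psi,\vec\Psi\big)\to\big((k-\mathcal{B})^{-1}\psi,\psi\big).
\]
So the spectral measures converge weakly, and $p_\eps(y)\to(e^{|y|\mathcal{B}}\psi,\psi)$ for every $y$. From $w\psi''=\psi$ we get $\mathcal{B}\psi'=\psi$, and $\psi'\in L^2$. Thus the limit has integral $-2(\psi',\psi)=\psi^2(0)=1$. By Scheff\'e's lemma the convergence holds in $L^1$.

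To compute the limit, put $\theta=2\sqrt w$ and multiply functions by $\sqrt{2w}$. This is a unitary map onto $L^2(d\theta/\theta)$. It takes $\mathcal{B}$ to $\frac14((\theta\partial_\theta)^2-\theta^2-1)$ and $\psi$ to $\theta^2K_1(\theta)/\sqrt2$. The new operator has eigenfunctions $K_{i\mu}(\theta)$ with eigenvalues $-(1+\mu^2)/4$, and its Plancherel measure is $2\pi^{-2}\mu\sinh(\pi\mu)\,d\mu$ (the Kontorovich -- Lebedev transform). By \cite[6.576.4]{GRy},
\[
\int_0^\infty\theta K_1(\theta)K_{i\mu}(\theta)\,d\theta=\frac{\pi^2(1+\mu^2)}{4(1+\cosh\pi\mu)} .
\]
This gives (\ref{p0}). $\square$

\subsection{Proof of Theorem \ref{t:1}}\label{s:t1}

Call a family $(\mathsf{n}_\tau)_{\tau\ge0}$ of finite measures on $\mathbb{R}$ \textit{regular} if it has constant mass and, for each $k\in\mathbb{R}$,
\[
\int e^{iky}\,\mathsf{n}_\tau(dy)=\int e^{i\tau\omega}\mu_k(d\omega)
\]
with a finite positive even measure $\mu_k$. Such a family is weakly continuous. Its Abel means are $\eps\int_0^\infty e^{-\eps\tau}\mathsf{n}_\tau d\tau$, and they determine it.

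\begin{lemma}\label{l:Levy}
Let $\mathsf{n}^{(n)}$ be regular families of masses $m_n\to m$. Suppose that for each $\eps>0$ their Abel means converge weakly to a measure $\mathsf{p}_\eps$, and that $\mathsf{p}_\eps\to m\delta_0$ weakly as $\eps\to\infty$. Then $\mathsf{n}^{(n)}_\tau$ converges weakly for each $\tau$, and the limit is a regular family with Abel means $\mathsf{p}_\eps$.
\end{lemma}

\textit{Proof.} Denote Fourier transforms by hats. We have $\mu_k^{(n)}(\mathbb{R})\le m_n$ and
\[
\int\frac{\eps^2}{\eps^2+\omega^2}\,d\mu_k^{(n)}\to\hat{\mathsf{p}}_\eps(k),\qquad\text{so}\qquad\limsup_n\int\frac{\omega^2}{\eps^2+\omega^2}\,d\mu_k^{(n)}\le m-\hat{\mathsf{p}}_\eps(k).
\]
The right-hand side tends to zero as $\eps\to\infty$, so the measures $\mu_k^{(n)}$ are tight. Their limit is determined by $\hat{\mathsf{p}}_\eps(k)$, $\eps>0$. Hence $\hat{\mathsf{n}}_\tau^{(n)}(k)$ converges for all $\tau$ and $k$.

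Since $1-\cos\tau\omega\le C_\tau\omega^2/(1+\omega^2)$, the limit differs from $m$ by at most $C'_\tau(m-\hat{\mathsf{p}}_1(k))$. So it is continuous at $k=0$, and L\'evy's continuity theorem applies. $\square$

\medskip
The family (\ref{nuW}) is regular. To see this, let $\mathcal{T}(X)=W^{-1}\E\,\tr X_{00}$. This is a trace on bounded covariant operators. Let $H_k=e^{ikx}He^{-ikx}$, which is covariant, and put
\[
O_t=e^{itH}f^{1/2}(H)f^{1/2}(H_k)e^{-itH_k}.
\]
The Fourier transform of (\ref{nuW}) at the point $kW$ and time $\tau W^2=t-t'$ equals
\[
\mathcal{T}\big(f(H)e^{i(t-t')H}f(H_k)e^{-i(t-t')H_k}\big)=\mathcal{T}(O_{t'}^*O_t).
\]
So it is positive definite in time. It is real by the symmetry $x\to-x$, and Bochner's theorem gives $\mu_k$.

Now fix $\eps'>0$ and put $\eta=\eps'/2W^2$. By the Ward identity,
\[
\rho_W(E):=\frac{\eta}{\pi W}\sum_x\E\,\tr|\cG_{x0}|^2=\frac1{\pi W}\E\,\Im\tr\cG_{00}
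\]
is a probability density in $E$. By Theorems \ref{t:2} and \ref{t:3}, $\rho_W(E)\to\rho(E)$ whenever $\rho(E)>0$. By Scheff\'e's lemma $\rho_W\to\rho$ in $L^1(\mathbb{R})$. In particular, the energies outside the bulk give no contribution in the limit.

In (\ref{Pl}) we may replace $f(H)$ by $f(E)$. Indeed, the square of the error in the corresponding $L^2$ norm is at most
\[
\sup_\lambda\frac\eta\pi\int\frac{|f(\lambda)-f(E)|^2}{(\lambda-E)^2+\eta^2}\,dE\to0 .
\]
Hence, by Theorem \ref{t:2}, the Abel means of $\nu^{W,f}$ with parameter $\eps'$ converge weakly to the measure
\begin{equation}\label{Abel}
\varphi\mapsto\int_{\rho>0}dE\,\rho(E)f^2(E)\int\varphi(\ell(E)y)\,p_{t_*(E)\eps'}(y)\,dy .
\end{equation}
By Theorem \ref{t:3} this measure concentrates at the origin as $\eps'\to\infty$. So Lemma \ref{l:Levy} shows that $\nu_\tau^{W,f}$ converges to a regular family $\nu_\tau^f$ with Abel means (\ref{Abel}).

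Theorem \ref{t:2} holds for arbitrary sequences $\eta_W$, so a diagonal argument shows that $p_\eps$ is weakly continuous in $\eps$. Choose $f_n$ such that the probability densities $\rho f_n^2$ shrink to a point of the bulk, and apply Lemma \ref{l:Levy} to $\nu^{f_n}$. After rescaling we obtain a regular family $\nu_\tau$ with Abel means $p_\eps$. The right-hand side of (\ref{main}) is then continuous in $\tau$ and has Abel means (\ref{Abel}). This proves (\ref{main}).

To prove (i), apply Lemma \ref{l:Levy} to the laws of $y/\sqrt{\tau_n}$ under $\nu_{\tau\tau_n}$, where $\tau_n\to0$. By Theorem \ref{t:3} their Abel means tend to $\frac12\sqrt\eps\,e^{-\sqrt\eps|y|}dy$. These are the Abel means of the heat kernel of $\partial_y^2$. Statement (ii) follows from the last claim of Theorem \ref{t:3}, since for bounded functions Abel convergence implies Ces\`aro convergence. $\square$

\section{Auxiliary results}\label{s:aux}

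We will use the following identities, which are immediate from (\ref{D}):
\begin{gather}\label{id}
\alpha'+\frac{2\alpha}\zeta=\beta'-\frac{2\beta}\zeta=-\kappa,\qquad\kappa^2+\frac{4\alpha\beta}{\zeta^2}=1,\\
\alpha+\beta=\zeta^2-\alpha'\zeta=\beta'\zeta-\zeta^2 .\notag
\end{gather}
The first of them gives (\ref{div}), and the second gives $|\kappa|\le1$.

\subsection{Proof of Proposition \ref{p:main}}

The formula for $P$ is the first rule in (\ref{rule1}). In this subsection products of differentials are computed by (\ref{rule1}) alone. From (\ref{rule1}) and (\ref{diff}),
\begin{gather}\label{L1}
\cL\log\det(1+wQ)=-w(1+w)q_w^2,\qquad\cL M_w=2w(1+w)q_wY_wM_w,\\
\cL Y_w=-q_w\big((1+2w)Y_w-2w(1+w)Y_w^2\big).\notag
\end{gather}

Put $Y=Y_u-Y_v=\zeta Y_uY_v$. Since $d\log F=\zeta\,\tr L_uL_v(dS\,S^*+S\,dS^*)$, we have $dS\cdot d\log F=YS$. Thus $df\cdot d\log F=\partial f$, where $\partial$ is the derivative along the vector field $S\mapsto YS$. By (\ref{diff}),
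\begin{gather}\label{L2}
\partial Q=-2Y(1-Q),\qquad\partial Y_w=-2Y\big(1-(1+w)Y_w\big)(1-wY_w),\\
\partial M_w=Y\big(1+2w-2w(1+w)Y_w\big)M_w .\notag
\end{gather}
Also $\partial_wY_w=-Y_w^2$ and $\partial_wM_w=-Y_wM_w$.

\textit{No sources.} By (\ref{L1}) and (\ref{L2}),
\begin{align*}
F^{-1}\cL F&=\alpha q_u^2+\beta q_v^2+\zeta\,\tr L_uL_v(1-Q)Y,\\
F^{-1}\cD F&=\alpha q_u^2+\beta q_v^2+\tr\big(-\alpha Y_u^2+\beta Y_v^2-\kappa Y\big).
\end{align*}
These agree, because
\[
\zeta^2(1-Q)=-\alpha(1+vQ)^2+\beta(1+uQ)^2-\kappa\zeta(1+uQ)(1+vQ).
\]
Hence $\cL F=\cD F$. It follows that $(\cL-\cD)(Ff)=F\Lambda f$, where
\begin{gather}
\Lambda=\cL+\partial-\cD-2\alpha q_u\partial_u+2\beta q_v\partial_v,\notag\\
\Lambda(f_1f_2)=f_1\Lambda f_2+f_2\Lambda f_1+df_1\,df_2-2\alpha\,\partial_uf_1\partial_uf_2-2\beta\,\partial_vf_1\partial_vf_2 .\label{Leib}
\end{gather}

\textit{One source.} Insert (\ref{L1}) and (\ref{L2}) into $\Lambda$, eliminate the mixed products by $Y_uY_v=Y/\zeta$, and use (\ref{id}). We obtain
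\begin{gather}\label{LY}
\Lambda Y_u=\alpha'(\partial_uY_u+q_uY_u)-2\beta\zeta^{-2}Y,\qquad\Lambda Y_v=\beta'(\partial_vY_v-q_vY_v)+2\alpha\zeta^{-2}Y,\\
\Lambda M_u=-\kappa Y_vM_u,\qquad\Lambda M_v=-\kappa Y_uM_v .\label{LM}
\end{gather}
Taking the trace of (\ref{LY}) with $\varphi$, we get $\cL(A,B)=\cK(A,B)$. The formula for $(\tilde A,\tilde B)$ follows because $\cL$ is invariant under $S\leftrightarrow S^*$.

\textit{Two sources.} The right-hand sides in (\ref{LM}) coincide, so $\Lambda Z=0$. For $w=u,v$ put
\[
k_w=j_w\tilde j_w,\qquad e_w=\tr\varphi\,(Y_wM_w)\chi(Y_wM_w)^*,
\]
and let primes denote derivatives in $w$. The last rule in (\ref{rule1}) gives $dj_w\,d\tilde j_w=2e_w$. Then (\ref{Leib}) and (\ref{LY}) yield
\begin{align}
\Lambda(\alpha k_u+\beta k_v)={}&2\alpha e_u+2\beta e_v-\mathcal{R}+(2\alpha+\kappa\alpha')k_u+(\kappa\beta'-2\beta)k_v\notag\\
&-4\alpha\beta\zeta^{-2}(j_u-j_v)(\tilde j_u-\tilde j_v),\label{two1}\\
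\Lambda\,\tr\varphi Z\chi Z^*={}&\tr\varphi\,dZ\,\chi\,dZ^*-2\alpha e_u-2\beta e_v,\label{two2}
\end{align}
where
\[
\mathcal{R}=\alpha\alpha'k_u'+2\alpha^2j_u'\tilde j_u'+\beta\beta'k_v'+2\beta^2j_v'\tilde j_v'.
\]
By (\ref{diff}) and the first two rules in (\ref{rule1}),
\begin{align*}
\tr\varphi\,dM_w\,\chi\,dM_{w'}^*={}&(1+w)(1+w')\,\tr\varphi QL_wL_{w'}\cdot\tr\chi\tilde Q\tilde L_w\tilde L_{w'}\\
&+ww'\,\tr\varphi Q(1-Q)L_wL_{w'}\cdot\tr\chi\tilde Q(1-\tilde Q)\tilde L_w\tilde L_{w'} .
\end{align*}
Here
\[
QL_uL_v=\frac{vY_v-uY_u}\zeta,\qquad Q(1-Q)L_uL_v=\frac{(1+v)Y_v-(1+u)Y_u}\zeta,
\]
and for $w=w'$ these quotients become derivatives. Summing the four terms, we get
\begin{align*}
\tr\varphi\,dZ\,\chi\,dZ^*={}&\mathcal{R}+(1-2\alpha)k_u+(1+2\beta)k_v+2\kappa\zeta^{-1}(\alpha k_u-\beta k_v)\\
&-4\alpha\beta\zeta^{-2}(j_u\tilde j_v+j_v\tilde j_u).
\end{align*}
By (\ref{id}), the sum of (\ref{two1}) and (\ref{two2}) is therefore
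\[
(1-\kappa^2-4\alpha\beta\zeta^{-2})(k_u+k_v)=0 .
\]
This means that $\cL\Phi=\cD\Phi$. $\square$

\subsection{Proof of Lemma \ref{l:reg}}

Let $\mathsf{t}_i$ be the non-zero eigenvalues of $Q$. Choose orthonormal eigenvectors $e_i$ of $Q$ and $\tilde e_i$ of $\tilde Q$ such that $S\tilde e_i=\sqrt{1-\mathsf{t}_i}\,e_i$. Write $\varphi_{ik}=(e_i,\varphi e_k)$, $\chi_{ik}=(\tilde e_i,\chi\tilde e_k)$, $U_i=1+u\mathsf{t}_i\in[0,1]$ and $U'_i=1+v\mathsf{t}_i\ge1$. Then
\[
F=\prod_i\frac{U_i}{U_i'},\qquad A=F\sum_i\frac{\varphi_{ii}\mathsf{t}_i}{U_i},\qquad B=F\sum_i\frac{\varphi_{ii}\mathsf{t}_i}{U_i'},
\]
and
\[
\Phi=F\sum_{i,k}\mathsf{t}_i\mathsf{t}_k\Big[\varphi_{ii}\chi_{kk}\Big(\frac\alpha{U_iU_k}+\frac\beta{U_i'U_k'}\Big)+\varphi_{ki}\chi_{ik}\frac{\zeta^2\sqrt{(1-\mathsf{t}_i)(1-\mathsf{t}_k)}}{U_iU_kU_i'U_k'}\Big].
\]
All denominators $U_i$ cancel against $F$, except in the terms of $\Phi$ with $i=k$. For these terms use
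\[
\alpha(U_i')^2+\zeta^2(1-\mathsf{t}_i)=U_i\big(\alpha+\zeta^2-(1+u)v^2\mathsf{t}_i\big).
\]
After the cancellation, each differentiation in $u$ or $v$ costs at most a factor $C(1+q)$. This proves smoothness and the bounds on the derivatives.

Near the origin $\Phi=\zeta j\tilde j+O(\zeta^2)$, which is the first relation of (\ref{Phi0}). The second follows from the operator inequalities $FY_u\le Q$, $(1+u)\tilde Y_u\le\tilde Q$, $Y_v\le Q$ and $FZZ^*\le\zeta^2Q$. $\square$

\subsection{Analysis of $\Psi$ and $\cK_\eps$}\label{s:Psi}

For $(A,B)\in\mathcal{C}$ we have $|A-B|\le C\zeta$ near the origin, so $\cK_\eps(A,B)$ is bounded there. The weights $\alpha\zeta^{-2}$ and $\beta\zeta^{-2}$ are locally integrable. By (\ref{id}), integration by parts gives
\begin{multline*}
-\big(\cK(A,B),(A,B)\big)=\int_\Omega\Big[\alpha\big(\alpha|A_u|^2+\beta|A_v|^2\big)+\beta\big(\alpha|B_u|^2+\beta|B_v|^2\big)\\+\frac{2\alpha\beta}{\zeta^2}|A-B|^2\Big]\frac{dudv}{\zeta^2},
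\end{multline*}
since the boundary terms on $\zeta=\zeta_0$ are $O(\zeta_0)$. Thus $\cK_\eps$ is symmetric on $\mathcal{C}$, and its Friedrichs extension is negative with trivial kernel.

\begin{lemma}\label{l:Psi}
The function (\ref{Psi}) is the only bounded smooth solution of $\cD\Psi=\eps\zeta\Psi$ on $\Omega$ with $\Psi(0,0)=1$. Moreover, $\vec\Psi$ and $\nabla\Psi=(\Psi_u,-\Psi_v)$ belong to $\mathcal{C}$, and $\cK_\eps\nabla\Psi=-\eps\vec\Psi$.
\end{lemma}

\textit{Proof.} The function $\Psi$ is entire in $u$ and decreases rapidly in $v$ with all derivatives. By the Wronskian relation $\Psi(w,w)=1$. Put $\Xi=\frac12\theta_1\theta_2I_1(\theta_1)K_1(\theta_2)$. The Bessel equations give
\[
\Psi_u+\Psi_v=\frac{\zeta\,\Xi}{(1+u)(1+v)},\quad\Psi_{uu}=\frac{\eps\Psi}{1+u}-\frac{\Xi}{(1+u)^2},\quad\Psi_{vv}=\frac{\eps\Psi}{1+v}+\frac{\Xi}{(1+v)^2}.
\]
These imply $\cD\Psi=\eps\zeta\Psi$ and $\nabla\Psi\in\mathcal{C}$. Differentiating the equation in $u$ and in $v$, and using $\kappa_u=2\beta\zeta^{-2}$, $\kappa_v=2\alpha\zeta^{-2}$, we obtain $\cK_\eps\nabla\Psi=-\eps\vec\Psi$.

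Let $f$ be the difference of two bounded smooth solutions, so that $|f|\le C\zeta$. Suppose that for some $\delta>0$ the function $f-\delta v$ takes a positive value. Then it attains its maximum at a point other than the origin.

On the sides $u=0$, $u=-1$ and $v=0$ we have $\kappa=1$, $-1$ and $-1$ respectively. So on each side the normal second derivative drops out of $\cD$ and the drift points inside $\Omega$. Therefore $\cD(f-\delta v)\le0$ at the maximum, wherever it lies. At this point $\eps\zeta f\le-\delta\kappa\le\delta$, and hence $f^2\le C\delta/\eps$.

Thus $f-\delta v\le(C\delta/\eps)^{1/2}$ on $\Omega$. Letting $\delta\to0$ we get $f\le0$, and by symmetry $f=0$. $\square$

\end{document}
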